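\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\R{\mathbf R}\def\HH{\mathbb H}
\def\G{\Gamma}\def\e{\epsilon}\def\hgt{\operatorname{ht}}
\def\OO{\mathrm O}\def\arcosh{\operatorname{arcosh}}\def\re{\operatorname{Re}}

\title{Low-lying geodesics over every real quadratic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the analogue of McMullen's arithmetic chaos conjecture for cusped arithmetic hyperbolic manifolds of dimension at least four: a single compact set contains exponentially many closed geodesics defined over each real quadratic field. On an explicit four-dimensional orbifold, every integer $t\ge3$ is the trace of at least $t^{1-o(1)}$ closed geodesics of height at most $25$. The same idea gives a quaternionic form of Zaremba's conjecture, for every positive integer denominator and with bound $13$. In dimensions two and three, which include McMullen's original problem, our result is conditional on a counting theorem announced by Shkredov.
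\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $q$ be an isotropic quadratic form of signature $(n,1)$ on $V=\Q^{n+1}$. Isotropy is automatic when $n\ge4$. We write
\[
(v,w)=q(v+w)-q(v)-q(w),
\]
and we take for $\HH^n$ one sheet of $\{q=-1\}$ in $V\otimes\R$, so that $2\cosh d(p,p')=|(p,p')|$. For a lattice $L\subset V$, let $\OO(L)$ be the group of isometries of $L$ that preserve $\HH^n$. We fix a group $\G$ of isometries of $\HH^n$ commensurable with $\OO(L)$ and put
\[
M=\G\backslash\HH^n .
\]
This is a cusped orbifold of finite volume. We call $\G$ a \emph{congruence group} if it contains the kernel of $\OO(L)\to\mathrm{GL}(L/NL)$ for some $N$. This does not depend on $L$.

Let $\Pi\subset V$ be a rational plane of signature $(1,1)$ with no rational isotropic line. Its two isotropic lines are conjugate over a real quadratic field $K$. The geodesic $(\Pi\otimes\R)\cap\HH^n$ projects to a closed geodesic of $M$, which we say is \emph{defined over $K$}. Closed geodesics are always counted as subsets of $M$, and the length of one is the least positive translation length in the stabilizer of a lift. For $C\subset M$ let
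\[
\mathcal N_{C,K}(\ell)=\#\{\text{closed geodesics in $C$, defined over $K$, of length}\le \ell\}.
\]

\begin{thm}[Main Theorem]\label{main}
Suppose $n\ge4$. There are a compact set $C\subset M$ and $\kappa>0$ such that for every real quadratic field $K$,
\begin{equation}\label{chaos}
\liminf_{\ell\to\infty}\frac{\log \mathcal N_{C,K}(\ell)}{\ell}\ge\kappa .
\end{equation}
If $\G$ is a congruence group, one can take $\kappa=1/2$.
\end{thm}

On the modular surface, closed geodesics over $K$ in a compact set correspond to periodic continued fractions in $K$ with bounded partial quotients. There \eqref{chaos} is McMullen's \emph{arithmetic chaos conjecture}, in the form given by Bourgain and Kontorovich \cite[\S1.1]{BK4}. For comparison, $1/2$ is the growth rate of \emph{all} closed geodesics over $K$ on the modular surface.

Wilson \cite{Wi} and McMullen \cite{Mc} found infinitely many such modular geodesics in a compact set depending on $K$. Mercat \cite{Me} showed that Zaremba's conjecture removes the dependence on $K$. The explicit families in these works grow polynomially in the length; see \cite{KKOS} for recent counts.

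Bourgain and Kontorovich \cite{BK4} approach the problem through a local-global conjecture for traces. It predicts that every large integer is the trace of many geodesics in a fixed compact set. We can prove such a statement, with no exceptional traces, in dimension four. Define the \emph{height} of $p\in\HH^n$ by
\[
\hgt_L(p)=\max\{|(w,p)|^{-1}: w\in L,\ w\neq0,\ q(w)=0\}.
\]
It is invariant under $\OO(L)$. Consider the example
\begin{equation}\label{example}
L=\Z^5,\qquad q(x,y,z)=z_1^2+z_2^2+z_3^2-xy .
\end{equation}
The point $(\xi,h)$ of the upper half space corresponds to $h^{-1}(|\xi|^2+h^2,1,\xi)$, and the vector $w=(1,0,0)$ contributes the usual height $h$. We say that an isometry with translation length $\ell$ has \emph{trace} $2\cosh(\ell/2)$.

\begin{thm}\label{traces}
For the form \eqref{example} and every integer $t\ge3$, the orbifold $\OO(L)\backslash\HH^4$ has $\gg_\e t^{1-\e}$ distinct closed geodesics on which $\hgt_L\le25$ and which are axes of elements of trace $t$. They are defined over $\Q(\sqrt{t^2-4})$.
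\end{thm}

We turn now to continued fractions. Let $\mathcal H$ be the ring of Hurwitz quaternions. Every real quaternion lies within $1/\sqrt2$ of $\mathcal H$. The expansion of a quaternion $\alpha$ is given by $\alpha_0=\alpha$ and
\[
\alpha_{j+1}=(\alpha_j-b_j)^{-1},
\]
where $b_j$ is any point of $\mathcal H$ nearest to $\alpha_j$. It stops when $\alpha_j=b_j$.

\begin{thm}\label{zaremba}
For every integer $d\ge2$ there are $\gg_\e d^{1-\e}$ quaternions $a\in\mathcal H$, with $|a|<3d$ and $|a|^2$ coprime to $d$, such that the partial quotients of $a/d$ satisfy $|b_j|<13$ for all $j\ge1$.
\end{thm}

The implied constants in Theorems \ref{traces} and \ref{zaremba} are positive but ineffective. The bounds $25$ and $13$ are not optimized.

For ordinary continued fractions, Zaremba's conjecture was proved for almost all denominators by Bourgain and Kontorovich \cite{BKZ}, and with bound $5$ by Huang \cite{Hu}. The uniform congruence counting of Magee, Oh and Winter \cite{MOW} leads to a power saving in the exceptional set. Results of this kind do not reach a fixed field, because the traces of its units form an exponentially sparse sequence. Recent preprints of Shkredov \cite{Sh} and Zhang \cite{Zh} announce Zaremba's conjecture itself, with a very large bound. In particular \cite{Sh} announces a counting theorem that contains the following statement.

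\begin{dfn}[Hypothesis (Z)]\label{Z}
There are $A,P\in\mathbb N$ and $\eta>0$ with the following property. For every sufficiently large $d$ coprime to $P$, at least $d^\eta$ reduced fractions $a/d\in(0,1)$ have all partial quotients at most $A$.
\end{dfn}

\begin{thm}\label{low}
Assume Hypothesis (Z). Then for $n=2$ and $n=3$ there are also a compact set $C\subset M$ and $\kappa>0$ such that \eqref{chaos} holds for every $K$. On the modular surface one can take $\kappa=\eta/4$. In particular (Z) implies the arithmetic chaos conjecture.
\end{thm}

Theorem \ref{low} is a counting version of Mercat's argument \cite{Me}. We have not verified the announced proof of (Z), so we keep it as a hypothesis. It is used nowhere else. Thus we fall short of an independent solution on the modular surface, and we prove nothing new about Hensley's conjecture or the local-global conjectures for $\mathrm{SL}_2(\Z)$. Our unconditional results are the higher dimensional Theorems \ref{main}--\ref{zaremba}.

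\subsection{Ideas of proof}
A rational anisotropic subspace of $V$ of signature $(r,1)$ gives a compact totally geodesic suborbifold of $M$, and every geodesic in it is low-lying. This is the source of the circles of badly approximable complex numbers studied by Hines \cite{Hi}.

Finitely many such subspaces can never prove Theorem \ref{main}. Each of them is anisotropic over some $\Q_p$, so it contains no plane defined over a field $K$ in which $p$ splits. A field split at all of these primes is therefore missed.

Our geodesics lie \emph{near} one such suborbifold, but not in it. We take two mirrors that pass within a bounded distance of an anisotropic hyperplane of $\HH^4$. Their common perpendicular stays near the hyperplane. Reflecting it in the mirrors produces a closed geodesic, and the reflections preserve height. Closing a geodesic by folding a segment is an idea we take from \cite{Me}.

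It remains to prescribe the distance between the mirrors. In dimension four this amounts to representing an integer by a positive definite \emph{ternary} form. The bounded freedom in placing the second mirror lets us choose the residue class of that integer, and this removes the obstruction at $p$. Reducing a thin problem to classical quadratic forms through a lower dimensional lattice goes back to Sarnak \cite{Sa}; see also Kontorovich's work \cite{Ko} on Soddy packings. In dimension three our form would be binary, with obstructions at infinitely many primes, and the method stops.

\section{Quaternionic continued fractions}

The mechanism is easiest to see in Theorem \ref{zaremba}. We use the following consequence of Gauss's class number formula for three squares and Siegel's lower bound for class numbers \cite{Si2}.

\begin{lemma}\label{gauss}
A positive integer $\nu\equiv1,2\pmod 4$ has $\gg_\e\nu^{1/2-\e}$ representations as a sum of three squares.
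\end{lemma}

Put $k=1$ if $d$ is even and $k=-1$ if $d$ is odd. Then $7d^2+k\equiv1,2\pmod4$. Hence there are $\gg_\e d^{1-\e}$ quaternions $a$ with integer coordinates such that
\begin{equation}\label{sphere}
\re a=0,\qquad |a|^2=7d^2+k .
\end{equation}
Clearly $|a|<3d$ and $|a|^2$ is coprime to $d$. Fix such an $a$ and let $\alpha=a/d$.

\begin{lemma}\label{dioph}
If $x,y\in\mathcal H$ with $x\ne0$ and $y\ne\alpha x$, then $|x|\,|y-\alpha x|>1/6$.
\end{lemma}

\begin{proof}
Write $r=y-\alpha x$ and $\theta=|x||r|$, and suppose that $\theta\le1/6$. Nonzero elements of $\mathcal H$ have modulus at least $1$, and $dr\in\mathcal H$. Therefore $|r|\le\theta$ and $|x|/d\le\theta$. By \eqref{sphere}, the two integers
\[
I_1=2\re(\bar xy),\qquad I_2=|y|^2-7|x|^2
\]
can be written as
\[
I_1=2\re(\bar xr),\qquad I_2=k|x|^2/d^2+2\re(\overline{\alpha x}\,r)+|r|^2 .
\]
Since $|\alpha|^2\le 29/4$, we get $|I_1|\le2\theta<1$ and $|I_2|\le2\theta^2+\sqrt{29}\,\theta<1$. So both integers vanish. Then $yx^{-1}$ is a rational quaternion with real part $0$ and norm $7$. This is impossible, because $7$ is not a sum of three rational squares.
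\end{proof}

\begin{proof}[Proof of Theorem \ref{zaremba}]
Starting from $(x_{-1},y_{-1})=(0,1)$ and $(x_0,y_0)=(1,b_0)$, define
\[
x_j=x_{j-1}b_j+x_{j-2},\qquad y_j=y_{j-1}b_j+y_{j-2},\qquad r_j=y_j-\alpha x_j .
\]
Whenever $\alpha_{j+1}$ is defined, induction on $j$ gives
\[
r_j\alpha_{j+1}=-r_{j-1},\qquad x_j\alpha_{j+1}+x_{j-1}=\alpha_1\cdots\alpha_{j+1}.
\]
Since $|\alpha_i|\ge\sqrt2$ for $i\ge1$, we have $0<|r_j|=|\alpha_1\cdots\alpha_{j+1}|^{-1}<1$. In particular $x_j\ne0$.

Put $s_j=|x_j||r_{j-1}|$. Then $s_0=1$, and for $j\ge1$ the second identity gives
\[
s_j\le1+\frac{s_{j-1}}{|\alpha_j||\alpha_{j+1}|}\le1+\frac{s_{j-1}}2 .
\]
Thus $s_j\le2$. By Lemma \ref{dioph},
\[
|\alpha_{j+1}|=\frac{s_j}{|x_j||r_j|}<12,
\]
and so $|b_{j+1}|<12+1/\sqrt2<13$.
\end{proof}

\section{Construction of low-lying geodesics}\label{construction}

\subsection{Geometric preliminaries}
We need two general facts. The first is that for every $R$ the set $\{\hgt_L\le R\}$ is compact modulo $\OO(L)$. Indeed, the quotient is the union of a compact set and finitely many cusp neighborhoods. Each cusp comes from an isotropic vector $w\in L$, and $(w,p)\to0$ as $p$ goes out along that cusp.

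The second fact lets us count lifts in place of closed geodesics.

\begin{lemma}\label{lifts}
Let $B\subset\HH^n$ be compact. A closed geodesic of $M$ of length at most $\ell$ has $O_{\G,B}(1+\ell)$ lifts that meet $B$.
\end{lemma}

\begin{proof}
Fix one lift $\lambda$, and cover a period of it by $O(1+\ell)$ balls of radius $1$. Every lift meeting $B$ has the form $g\lambda$ with $g\in\G$, where $gD$ meets $B$ for one of these balls $D$. In that case $gD$ lies in the closed $2$-neighborhood $B'$ of $B$. If $g$ and $g_0$ both have this property for the same $D$, then $gg_0^{-1}B'$ meets $B'$. By discreteness this leaves $O_{\G,B}(1)$ choices of $g$ for each $D$.
\end{proof}

\subsection{An anisotropic hyperplane}
For the rest of this section we work with the following data. We are given a positive definite ternary lattice $T$ with integer valued quadratic form $q_T$, and an integer $m\ge2$ which $q_T$ does not represent over $\Q$. On $\Lambda=\Z^2\oplus T$ we put
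\[
q(x,y,z)=q_T(z)-xy .
\]
This form has signature $(4,1)$. Let
\[
f=(m,-1,0),\qquad \varphi(v)=(v,f)=x-my ,
\]
so that $q(f)=m$. On the kernel of $\varphi$ we have $q=q_T(z)-my^2$, which has no nontrivial rational zero. Therefore
\begin{equation}\label{aniso}
|\varphi(w)|\ge1\quad\text{for every nonzero isotropic } w\in\Lambda .
\end{equation}

\begin{lemma}\label{height}
If $p\in\HH^4$ and $|\varphi(p)|\le s$, then $\hgt_\Lambda(p)\le s/2+\sqrt{m+s^2/4}$.
\end{lemma}

\begin{proof}
Let $w\in\Lambda$ be nonzero and isotropic, and put $r=(w,p)$ and $u=\varphi(p)$. Since $(p,p)=-2$, we can write $w=-\frac r2p+w'$ and $f=-\frac u2p+f'$ with $w',f'\perp p$. Then
\[
(w',w')=r^2/2,\qquad (f',f')=2m+u^2/2 .
\]
The form is positive definite on $p^\perp$. By \eqref{aniso} and Cauchy--Schwarz,
\[
1\le|(w,f)|=\bigl|-ru/2+(w',f')\bigr|\le|r|\Bigl(s/2+\sqrt{m+s^2/4}\Bigr).\qedhere
\]
\end{proof}

\subsection{Two reflections}
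If $v\in\Lambda$ and $q(v)=1$, then the reflection $\sigma_v(w)=w-(w,v)v$ lies in $\OO(\Lambda)$. Let $t\ge3$ and $y\ge0$ be integers, and suppose that $z\in T$ satisfies
\begin{equation}\label{ternary}
q_T(z)=y^2+ty+1 .
\end{equation}
Define
\[
e=(1,-1,0),\qquad e_z=(y+t,y,z),\qquad \gamma_z=\sigma_e\sigma_{e_z}.
\]
Direct calculation gives
\begin{equation}\label{gram}
q(e)=q(e_z)=1,\quad (e,e_z)=t,\quad \varphi(e)=m+1,\quad \varphi(e_z)=t-(m-1)y .
\end{equation}
The restriction of $q$ to the span of $e$ and $e_z$ is $X^2+tXY+Y^2$. This span therefore defines a geodesic $\lambda_z\subset\HH^4$ over $\Q(\sqrt{t^2-4})$.

\begin{prop}\label{core}
Suppose that $|t-(m-1)y|\le k$, where $k\ge m+1$, and put
\[
s=\frac{3k+2(m+1)}{\sqrt5}.
\]
Then:
\begin{enumerate}
\item $\gamma_z$ translates $\lambda_z$ through the distance $2\arcosh(t/2)$;
\item $\hgt_\Lambda\le s/2+\sqrt{m+s^2/4}$ at every point of $\lambda_z$;
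\item $\lambda_z$ meets a compact set $B\subset\HH^4$ that depends only on $T$, $m$ and $k$;
\item for fixed $t$ and $y$, different solutions $z$ of \eqref{ternary} give different geodesics $\lambda_z$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) With suitable signs, the points
\[
p_0=\pm\frac{2e_z-te}{\sqrt{t^2-4}},\qquad p_1=\pm\frac{2e-te_z}{\sqrt{t^2-4}}
\]
lie on $\lambda_z$. They satisfy $(p_0,e)=(p_1,e_z)=0$ and $|(p_0,p_1)|=t$. So their distance is $\rho=\arcosh(t/2)$, and $\sigma_e$ and $\sigma_{e_z}$ act on $\lambda_z$ as the reflections in $p_0$ and $p_1$. The product is a translation through $2\rho$.

(2) By \eqref{gram} and $k\ge m+1$,
\[
\max(|\varphi(p_0)|,|\varphi(p_1)|)\le\frac{tk+2(m+1)}{\sqrt{t^2-4}}\le s,
\]
since the middle expression decreases for $t\ge3$. The points of the segment $[p_0,p_1]$ are
\[
\frac{\sinh(\rho-u)\,p_0+\sinh(u)\,p_1}{\sinh\rho},\qquad 0\le u\le\rho .
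\]
The two coefficients are nonnegative with sum at most $1$, so $|\varphi|\le s$ on the segment. Lemma \ref{height} now bounds the height there. The images of the segment under the group generated by $\sigma_e$ and $\sigma_{e_z}$ cover $\lambda_z$, and this group preserves $\hgt_\Lambda$.

(3) Write $p_0=(X,Y,Z)$. The relation $(p_0,e)=0$ says that $X=Y$. Hence $(m-1)|Y|=|\varphi(p_0)|\le s$ and $q_T(Z)=Y^2-1$. So $p_0$ lies in a fixed compact set.

(4) Suppose that $\lambda_z=\lambda_{z'}$. Then $(0,0,z'-z)=\xi e+\zeta e_z$ for some scalars $\xi,\zeta$. Adding the first two coordinates gives $\zeta(2y+t)=0$. Hence $\zeta=\xi=0$ and $z=z'$.
\end{proof}

\subsection{Proof of Theorem \ref{traces}}
Let $q_T$ be the sum of three squares and take $m=7$. Given $t\ge3$, let $y\ge0$ be a multiple of $4$ nearest to $t/6$. Then $|t-6y|\le12$, so Proposition \ref{core} applies with $k=12$ and $s=52/\sqrt5<24$. The height on each $\lambda_z$ is at most $12+\sqrt{151}<25$, and $\gamma_z$ has trace $t$.

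The integer $y^2+ty+1$ is congruent to $1$ modulo $4$ and is $\gg t^2$. By Lemma \ref{gauss}, equation \eqref{ternary} has $\gg_\e t^{1-\e}$ solutions. The corresponding geodesics $\lambda_z$ are distinct and all meet $B$. By Lemma \ref{lifts}, only $O(\log t)$ of them project to any one closed geodesic. This proves the theorem. \qed

\section{Ternary forms and the proof of the Main Theorem}

\subsection{Ingredients}
For a general form we replace Lemma \ref{gauss} by the following classical result. It combines Siegel's mass formula \cite{Si1} with his lower bound for $L(1,\chi)$ \cite{Si2}; see also \cite{DS}.

\begin{thm}[Siegel]\label{siegel}
Let $T_1,\dots,T_h$ represent the classes in the genus of a positive definite integral ternary lattice $T$. Suppose that $\nu>0$ is coprime to $2\det T$ and is represented by $T\otimes\Z_p$ for every prime $p$. Then
\[
\sum_{i=1}^h\#\{z\in T_i:q_{T_i}(z)=\nu\}\gg_{T,\e}\nu^{1/2-\e}.
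\]
\end{thm}

We will not need to know which class represents $\nu$, because all the classes lead to commensurable groups.

\subsection{Choice of the data}
Let $n\ge4$. Write $V=U\perp V_0$, where $U$ is a hyperbolic plane and $V_0$ is positive definite of dimension $n-1\ge3$.

Multiplying $q$ by a positive rational changes neither $M$ nor the fields of definition. We may therefore assume that $q(v_0)=1$ for some $v_0\in V_0$. After this normalization, choose coordinates on $U$ in which $q=-xy$. Extend $v_0$ to an orthogonal basis $v_0,\dots,v_{n-2}$ of $V_0$ with every $q(v_i)$ an integer. Put
\[
T=\Z v_0+\Z v_1+\Z v_2,\qquad R=\sum_{i\ge3}\Z v_i,\qquad D=8q(v_1)q(v_2).
\]
By the Hasse--Minkowski theorem, the classes $T_1,\dots,T_h$ in the genus of $T$ can all be realized as lattices in $T\otimes\Q$. Let
\[
\Lambda_i=\Z^2\oplus T_i,\qquad L_i=\Lambda_i\oplus R .
\]
The lattices $\Lambda_i$ span the same subspace, which defines a copy of $\HH^4$ in $\HH^n$. We regard $\OO(\Lambda_i)$ as a subgroup of $\OO(L_i)$ that acts trivially on $R$.

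A rational ternary form is anisotropic at an even number of places. As $T$ is definite, it is anisotropic over some $\Q_p$, and it then omits one square class of $\Q_p^\times$ \cite[Chapter IV]{Se}. Choose an integer $m\ge2$ in this class. Then Section \ref{construction} applies to each pair $(T_i,m)$.

Finally choose $N,j\ge1$ such that, for every $i$,
\begin{equation}\label{level}
g\in\OO(L_i),\quad g\equiv1\pmod N\quad\Longrightarrow\quad g^j\in\G .
\end{equation}
This is possible by commensurability. If $\G$ is a congruence group, we take $j=1$.

\subsection{Traces in a progression}

\begin{prop}\label{progression}
There is a compact set $C\subset M$ with the following property. For every integer $t\ge3$ with $t\equiv2\pmod{N^2D}$, the set $C$ contains $\gg_\e t^{1-\e}$ closed geodesics that are defined over $\Q(\sqrt{t^2-4})$ and have length at most $2j\arcosh(t/2)$.
\end{prop}

\begin{proof}
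Let $y$ be the least integer with
\[
y\ge\frac t{m-1},\qquad y+1\equiv N\pmod{ND}.
\]
Then $|t-(m-1)y|\le k$, where $k=(m-1)ND\ge m+1$ does not depend on $t$. We have
\[
y^2+ty+1=(y+1)^2+(t-2)y=N^2\nu
\]
for an integer $\nu\gg t^2$ with $\nu\equiv1\pmod D$.

If $p\mid D$, then $\nu$ is a square in $\Z_p$, so it is represented by a $p$-adic multiple of $v_0$. If $p\nmid D$, then $T\otimes\Z_p$ is unimodular of rank three with $p$ odd. It therefore contains a hyperbolic plane and represents all of $\Z_p$.

By Theorem \ref{siegel}, some $T_i$ contains $\gg_\e t^{1-\e}$ vectors $z'$ with $q(z')=\nu$. Each $z=Nz'$ solves \eqref{ternary}. Moreover
\[
e_z-e=\bigl((y+1)+(t-2),\ y+1,\ Nz'\bigr)\in NL_i .
\]
So $\sigma_{e_z}\equiv\sigma_e$ and $\gamma_z\equiv1$ modulo $N$. By \eqref{level}, $\gamma_z^j\in\G$. Hence $\lambda_z$ projects to a closed geodesic of $M$ of length at most $2j\arcosh(t/2)$.

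By Proposition \ref{core}(2), $\lambda_z$ lies in the set $\{p\in\HH^4:\hgt_{\Lambda_i}(p)\le H\}$, where $H$ does not depend on $t$. This set is compact modulo $\OO(\Lambda_i)$, hence also modulo the finite index subgroup $\OO(\Lambda_i)\cap\G$. Its image $C_i$ in $M$ is therefore compact. We take $C=C_1\cup\dots\cup C_h$.

By Proposition \ref{core}(3) and (4) and Lemma \ref{lifts}, only $O(\log t)$ of the vectors $z$ give any one closed geodesic of $M$. The count follows.
\end{proof}

\subsection{Proof of Main Theorem \ref{main}}
Let $C$ be as in Proposition \ref{progression}, and let $K$ be any real quadratic field. A suitable power of the fundamental unit gives a unit $u>1$ of norm $1$ with $u\equiv1\pmod{N^2D}$. For $r\ge1$, the integer $t_r=u^r+u^{-r}$ satisfies
\[
t_r\equiv2\pmod{N^2D},\qquad \Q\bigl(\sqrt{t_r^2-4}\bigr)=K,\qquad \arcosh(t_r/2)=r\log u .
\]
For large $\ell$, take $r=\lfloor \ell/(2j\log u)\rfloor$. Proposition \ref{progression} gives
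\[
\mathcal N_{C,K}(\ell)\gg_\e u^{r(1-\e)}\ge u^{-1}\exp\Bigl(\frac{(1-\e)\ell}{2j}\Bigr).
\]
Since $\e>0$ is arbitrary, \eqref{chaos} holds with $\kappa=1/(2j)$. \qed

\section{The modular surface}

In this section we prove Theorem \ref{low}. The construction is a geometric form of Mercat's \cite{Me}. We work in the upper half plane, where the height of $w$ is
\[
\max_{g\in\mathrm{SL}_2(\Z)}\operatorname{Im}(gw).
\]

\begin{lemma}\label{fold}
Let $a/d\in(0,1)$ be reduced, with partial quotients at most $A$. Then
\[
\gamma=\begin{pmatrix}1&4\\0&1\end{pmatrix}\begin{pmatrix}1-ad&a^2\\-d^2&1+ad\end{pmatrix}\in\mathrm{SL}_2(\Z)
\]
has trace $2-4d^2$ and fixed points $a/d+2\pm2\sqrt{1-d^{-2}}$. Its axis has height $O(A)$.
\end{lemma}

\begin{proof}
The trace and the fixed points are found by direct calculation. We first bound the height on the segment
\[
J=\{a/d+ih:4d^{-2}\le h\le1\}.
\]
The height of $w=a/d+ih$ is the maximum of $h/|cw+c'|^2$ over coprime integers $c,c'$. For $w\in J$ this quantity is at most $1$ if $c=0$ or $|c|\ge d$. If $0<|c|<d$, the bound on the partial quotients gives $|c|\,|ca/d+c'|\ge1/(A+2)$, and hence $|cw+c'|^2\ge2h/(A+2)$. So $J$ has height at most $(A+2)/2$.

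Now use the coordinate $\zeta=w-a/d$. In it $\gamma=r_1r_2$, where
\[
r_1(\zeta)=4-\bar\zeta,\qquad r_2(\zeta)=-\frac{\bar\zeta}{1-d^2\bar\zeta}.
\]
These are the reflections in the line $\re\zeta=2$ and in the semicircle on $[0,2/d^2]$. Let $I$ be the common perpendicular of the two mirrors.

One endpoint of $I$ is $2+2i\sqrt{1-d^{-2}}$, which lies at bounded distance from the endpoint $i$ of $J$. The inversion $\zeta\mapsto4/(d^2\bar\zeta)$ exchanges the two mirrors, and it also exchanges the endpoints of $J$. So the other endpoint of $I$ is at the same distance from $4i/d^2$. By convexity of the distance to $J$, all of $I$ lies within a bounded distance of $J$.

The union $I\cup r_1I$ is a period of the axis of $\gamma$. The map $r_1$ is the reflection $\zeta\mapsto-\bar\zeta$, which fixes $J$, followed by an integer translation. Hence the whole closed geodesic stays within a bounded distance of the image of $J$. This proves the height bound.
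\end{proof}

\begin{proof}[Proof of Theorem \ref{low}]
Given $K$, choose a unit $u>1$ of norm $1$ with $u\equiv1\pmod{2P}$. Then $d_r=(u^r+u^{-r})/2$ is an integer coprime to $P$, and $\Q(\sqrt{d_r^2-1})=K$.

For large $r$, Hypothesis (Z) and Lemma \ref{fold} provide at least $d_r^\eta$ distinct axes that are defined over $K$ and have height $O(A)$. Their translation lengths are at most $4\log(2d_r)$, and their top points lie in a fixed compact set. By Lemma \ref{lifts} they give $\gg d_r^\eta/\log d_r$ closed geodesics. Since $d_{r+1}/d_r$ is bounded, \eqref{chaos} holds on the modular surface with $\kappa=\eta/4$.

In general, $V$ contains an isotropic rational subspace of signature $(2,1)$. Such a space is similar to the space of binary quadratic forms with the discriminant. So a finite index subgroup of $\mathrm{PSL}_2(\Z)$ embeds in $\G$, stabilizing a copy of $\HH^2$. The axes above lie in this copy and project into a compact subset of $M$ that does not depend on $K$. Their lengths are multiplied by at most a constant $j$ that depends only on $M$. Applying Lemma \ref{lifts} to $\G$ gives \eqref{chaos} with $\kappa=\eta/(4j)$.
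\end{proof}

\end{document}
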